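\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On algebraic division rings in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime. We construct a division ring of characteristic $p$ that is algebraic over its centre, is generated by two elements as an algebra over its centre, and is infinite-dimensional over it. Together with a recent example in characteristic zero, this shows that Kurosh's problem for division rings has a negative answer in every characteristic. As an application, Makar-Limanov's conjecture on free subalgebras of division rings fails in every characteristic.
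\end{abstract}

\subjclass[2020]{12E15, 16K40, 16S10}
\keywords{Division rings, Kurosh problem, free subalgebras, generic matrices}

\maketitle

\section{Introduction}

Let $D$ be a division ring with centre $F$. Much of the work on infinite-dimensional division rings has been driven by the expectation that $D$ must contain large subobjects unless it is locally finite-dimensional. Lichtman \cite{Li} conjectured that $D^*$ contains a non-cyclic free group whenever $D\ne F$. Makar-Limanov \cite{ML} conjectured that $D$ contains a free algebra on two generators whenever it is finitely generated and infinite-dimensional over $F$. The oldest form of this expectation is the problem of Kurosh \cite{Ku}, which asks only whether such a $D$ must contain one element that is transcendental over $F$.

There are many positive results. Chiba \cite{Chi} proved Lichtman's conjecture when $F$ is uncountable, and Bell and Rogalski \cite{BR} found free subalgebras in quotient rings of Ore extensions over uncountable fields. Bell and Gon\c calves \cite{BG} proved Lichtman's conjecture for $K(x;\sigma,\delta)$ with $K$ an arbitrary field. Their proof passes to positive characteristic, where the Frobenius map reduces the question to finite-dimensional algebras. Kurosh's problem has a positive answer when the degrees of the elements are bounded and when $F$ is algebraic over a finite field \cite{Jac}; see also \cite{BDS}.

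In 2026, OpenAI \cite{OAI} constructed a counterexample to Kurosh's problem in characteristic zero. The construction uses that hypothesis in an essential way, and to our knowledge the problem has remained open in every positive characteristic. Our main result settles it.

\begin{theorem}\label{thm:main1}
Let $k$ be a countable field of characteristic $p>0$. Then there is a countable division ring $D$, with centre $F\supseteq k$, such that
\begin{enumerate}
\item every element of $D$ is algebraic over $F$;
\item $D$ is generated by two elements as an $F$-algebra;
\item $D$ is infinite-dimensional over $F$.
\end{enumerate}
\end{theorem}

By the theorem of Jacobson just mentioned, one cannot take $F=k$ in general.

The outer frame of our proof comes from \cite{OAI}. One represents the generators by noncommutative power series over a finite-dimensional division algebra, makes one element $w$ at a time algebraic while keeping at least two free variables, and takes an ultraproduct. We also take from \cite{OAI} the ideas of minimizing the multiplicity of the generic eigenvalues of $w$, of grouping eigenvalues that move together, and of correcting errors by commutators. No result of \cite{OAI} is assumed.

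The difficulty in characteristic $p$ is inseparability, and it occurs twice. First, the argument of \cite{OAI} starts from the fact that a non-constant eigenvalue has a non-zero differential, which fails for $w=x^p$. We therefore use a noncommutative Newton polygon to replace each eigenvalue by a suitable root. Second, even when all the eigenvalues are separable, a function of them can have zero differential without being constant. For example, the trace of $x^p+[x,y]$ is $(\tr x)^p$. This creates obstructions that cannot be removed by correcting one degree at a time. We show that, at a well-chosen base point, an obstruction in degree $n$ is a $q$-th power, for a power $q$ of $p$, and can be removed by going back to degree $n/q$. We then show that this backtracking converges.

\begin{corollary}\label{cor:ML}
In every characteristic there is a division ring that is finitely generated and infinite-dimensional over its centre and contains no free algebra on two generators over its centre.
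\end{corollary}

Our examples have countable centre. We do not settle Kurosh's problem for uncountable centres, and we make no claim about Lichtman's conjecture.

The paper is organized as follows. In \S\ref{sec:pre} we introduce families and their translations, and we state the inductive step, Theorem \ref{thm:main2}. In \S\ref{sec:root} we give the Newton polygon argument. In \S\ref{sec:ample} we reduce the algebraicity of $w$ to a system of equations that is smooth apart from a bounded number of equations with large quadratic parts. We solve such systems in \S\ref{sec:solve}, and we prove Theorem \ref{thm:main1} and Corollary \ref{cor:ML} in \S\ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

Throughout, $k$ is a field of characteristic $p>0$, and $q$ denotes a power of $p$, possibly $1$. We write $z=(z_1,\dots,z_M)$ for noncommuting variables that commute with all coefficients, and $Z$ for a tuple of generic $r\times r$ matrices. Thus $F\nc z$ is a ring of noncommutative power series, while $F[[z]]$ and $F[[Z]]$ are commutative. If $C$ is a central simple $F$-algebra and $f\in C\nc z$, then $\det f(Z)\in F[[Z]]$ denotes the determinant of $f(Z)$ after splitting $C$. The \emph{lowest part} of a non-zero series is its first non-zero homogeneous component.

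Suppose that $F\supseteq\overline{\mathbb F}_p$ and $p\nmid r$. Let $\Delta_r$ be the symbol algebra of degree $r$ on two new indeterminates. If $C$ is a finite-dimensional central division $F$-algebra, then $C\otimes_F\Delta_r$ embeds in an iterated skew Laurent series ring over $C$, and so it is a division algebra. A finite-dimensional central division algebra remains one after a purely transcendental or Laurent series extension of its centre. If its degree is prime to $p$, the same holds on passing to the perfect closure. A \emph{generic tuple} in $\Delta_r$ is a tuple whose coordinates in a basis are further indeterminates. After splitting it becomes a tuple of generic matrices.

\begin{lemma}\label{lem:generic}
Let $F\supseteq\overline{\mathbb F}_p$.
\begin{enumerate}
\item If $C$ is a finite-dimensional central division $F$-algebra and $0\neq f\in C\nc z$, then $\det f(Z)\ne0$ for all large $r$ prime to $p$.
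\item Let $F$ be perfect and let $\Psi\in F\langle z\rangle$ be homogeneous of degree $n$, with $1\le n\le r$. If $\tr\Psi(Z)$ is a $q$-th power in $F(Z)$, then $\Psi\equiv f^q$ modulo sums of commutators, where $f$ is homogeneous of degree $n/q$ (and is zero if $q\nmid n$). In particular, if $\tr\Psi(Z)=0$ then $\Psi$ is a sum of commutators.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), replace $f$ by its lowest part. For large $r$ its value at a generic tuple in $\Delta_r$ is a non-zero element of a division algebra.

For (2), we may assume that $q>1$ and that no two words in $\Psi$ are cyclic permutations of each other. Suppose that the word $z_{i_1}\cdots z_{i_n}$ occurs in $\Psi$ and is the $h$-th power of a primitive word. The monomial $(Z_{i_1})_{12}(Z_{i_2})_{23}\cdots(Z_{i_n})_{n1}$ has coefficient $h$ in its trace and does not occur in the traces of the other words. Hence $p\mid h$. The $p$-th power map is well defined and additive modulo sums of commutators, so $\Psi\equiv f^p$ for some $f$. Then $\tr\Psi(Z)=(\tr f(Z))^p$, and we finish by induction on $q$.
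\end{proof}

\begin{definition}
Let $R$ be a $k$-algebra. A \emph{family} for $R$ is a $k$-algebra homomorphism
$$\rho\colon R\to A\nc{z_1,\dots,z_M},\qquad M\ge2,$$
where $A$ is a central division algebra, of finite degree prime to $p$, over a perfect field $F$ containing $k$ and $\overline{\mathbb F}_p$, and where $\rho(R)$ spans $A\nc z/(z)^2$ over $F$.
\end{definition}

We shall often move the base point of a family. For later use we allow a tuple $\lambda$ of central variables, and we consider a map $\rho\colon R\to A[[\lambda]]\nc z$ that becomes a family at $\lambda=0$.

Let $E\supseteq F$ be a field and let $\Delta$ be a central division $E$-algebra of degree $r$ prime to $p$ such that $A\otimes_F\Delta$ is a division algebra. Let $P\in\Delta^M$ generate $\Delta$. Choose a complement $V$ in $\Delta^M$ to the space of \emph{inner} tuples $([a,P_1],\dots,[a,P_M])$, $a\in\Delta$. Choose a basis $(\delta_j)$ of $V$ and put $\zeta=\sum\delta_j\zeta_j$, where the $\zeta_j$ are $(M-1)r^2+1$ new noncommuting variables. Let $\cO=E[[\varpi]]$, and let $F'$ be the perfect closure of $\Frac\cO$. Given $t\in\varpi\cO^M$, $\eps\in\varpi\cO^\times$, $\xi\in\varpi\Delta[[\varpi]]^M$, and a tuple $\lambda_0$ in $\varpi^2\cO$, the substitution
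\begin{equation}\label{eq:translate}
z\mapsto t+\eps(P+\xi+\zeta),\qquad \lambda\mapsto\lambda_0+\eps^2\lambda
\end{equation}
converges $\varpi$-adically. It yields a map $\rho'\colon R\to(A\otimes_F\Delta\otimes_EF')[[\lambda]]\nc{\zeta_j}$, which we call a \emph{translation} of $\rho$.

\begin{lemma}\label{lem:translate}
The map $\rho'$ becomes a family at $\lambda=0$.
\end{lemma}

\begin{proof}
Work modulo $\lambda$ and $(\zeta_j)^2$. The span of $\rho(R)$ contains elements congruent, modulo $(\lambda)+(z)^2$, to each $z_i$ and to each element of $A$. Hence the span of $\rho'(R)$ contains integral elements whose reductions modulo $\varpi$ are the elements of $A$ and the components of $P+\zeta$. By Nakayama's lemma it suffices to show that the components of $P+\zeta$ generate $\Delta\langle\zeta_j\rangle/(\zeta_j)^2$.

The subalgebra they generate maps onto $\Delta$. Its intersection with $(\zeta_j)$ is a $\Delta$-bimodule, so it has the form $\Delta\otimes U$ with $U\subseteq\sum E\zeta_j$. If $U$ were proper, a non-zero functional vanishing on $U$ would give a derivation of $\Delta$ sending $P$ to a non-zero element of $V$. This is impossible, since every $E$-derivation of $\Delta$ is inner.
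\end{proof}

The \emph{generic translation of size $r$} of a family is obtained by taking $P$ to be a generic tuple in $\Delta_r$, with $t=\xi=0$ and $\eps=\varpi$. Let $V_0$ be the space of tuples whose first component is zero. The inner tuples in $V_0$ form a space of dimension $r-1$, so we may and do choose $V$ such that $V\cap V_0$ has codimension $r-1$ in $V_0$.

Theorem \ref{thm:main1} will follow by repeated use of the next result.

\begin{theorem}\label{thm:main2}
Let $R$ be a $k$-algebra that has a family, and let $w\in R$. Then $R$ has a family $\rho\colon R\to A\nc z$ such that $\rho(w)$ is algebraic over the centre of $A$.
\end{theorem}

\section{Extracting a root}\label{sec:root}

In this section the variables are $y$ and $s=(s_1,s_2,\dots)$, and the corresponding generic $r\times r$ matrices are $Y$ and $S$. The first lemma uses the linearization trick of Higman \cite{Hig}, in the manner of Helton, Klep and Vol\v ci\v c \cite{HKV}.

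\begin{lemma}\label{lem:atom}
Let $K$ be algebraically closed. Give each $s_i$ weight $1$ and give $y$ a positive rational weight $\omega$. Let $G\in M_m(K\langle y,s\rangle)$ be homogeneous, with $G(y,0)=y^qI$. Suppose that for every $r$ we have $\det G(Y,S)=D_r^{mq}$, where $D_r$ is a polynomial with $D_r(Y,0)=\det Y$. Then there is $f\in K\langle s\rangle$ of weight $\omega$, possibly zero, such that $D_r=\det(Y-f(S))$ for all $r$.
\end{lemma}

\begin{proof}
Put $X_0=Y-I$ and $X_i=S_i$, so that $G=I$ at $X=0$. By repeated use of the identity
$$\det(a+bc)=\det\begin{pmatrix}a&b\\-c&I\end{pmatrix}$$
we find square matrices $N_i$ over $K$, independent of $r$, with $\det G=\det(I-\sum N_i\otimes X_i)$.

Regard $N=(N_i)$ as a module over a free algebra. Consider a composition factor, of multiplicity $n$, on which not all the generators act as zero. By the density theorem there is a polynomial $u$ without constant term that acts as an idempotent of rank one on this factor and as zero on the factors not isomorphic to it. Linearizing $1-Tu$ in the same way gives matrices $X_i(T)$ over $K[T]$ with
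$$\det\Big(I-\sum N_i\otimes X_i(T)\Big)=\det(I-Tu(N))=(1-T)^n.$$
The left side is an $mq$-th power in $K[T]$, so $mq\mid n$. Dividing all these multiplicities by $mq$, we obtain a tuple $N'$ with $D_r=\det(I-\sum N_i'\otimes X_i)$ for all $r$.

Since $D_1(y,0)=y$, the pencil $I-N'_0(y-1)-\sum N_i's_i$ has corank exactly one at $y=s=0$. Taking a Schur complement there, we obtain a scalar series $\gamma\in K\nc{y,s}$ such that $D_r$ is a unit multiple of $\det\gamma(Y,S)$ in $K[[Y,S]]$ for every $r$. Let $\bar\gamma$ be the part of $\gamma$ of lowest weight. For large $r$ prime to $p$ we have $\det\bar\gamma(Y,S)\neq0$, by Lemma \ref{lem:generic}. Since $D_r$ is homogeneous of weight $r\omega$ and contains $\det Y$, it follows that $\bar\gamma$ is a scalar multiple of $y-f(s)$, with $f$ of weight $\omega$. Comparing the parts of lowest weight now gives the result for all $r$.
\end{proof}

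\begin{proposition}\label{prop:newton}
Let $C$ be a central division algebra of degree $m$ over a field $L\supseteq\overline{\mathbb F}_p$, and let $\cO$ be a subring of $L$. Let $H\in C\nc{y,s}$ be such that $H(y,0)$ has lowest part $y^q$. Suppose that for every $r$ we have $\det H(Y,S)=D_r^{mq}$, where $D_r\in\cO[[Y,S]]$ and $D_r(Y,0)$ has lowest part $\det Y$. Then there is $\varphi\in\cO\nc s$, without constant term, such that every monomial of $H(y+\varphi,s)$ has degree at least $q$ in $y$.
\end{proposition}

\begin{proof}
If $H$ has no monomial of $y$-degree less than $q$, take $\varphi=0$. Otherwise let $\omega$ be the minimum of $\deg_s(u)/(q-\deg_y(u))$ over such monomials $u$, and give $y$ weight $\omega$. The part $G$ of $H$ of lowest weight satisfies $G(y,0)=y^q$ and $G\ne y^q$. Also $\det G(Y,S)=\bar D_r^{mq}$, where $\bar D_r$ is the part of $D_r$ of lowest weight.

By Lemma \ref{lem:atom} we have $\bar D_r=\det(Y-f(S))$, with $f$ defined over $\bar L$. The coefficient of $Y_{21}Y_{33}\cdots Y_{rr}$ in this determinant is $f(S)_{12}$. For large $r$ the coefficients of $f(S)_{12}$ include those of $f$, so $f\in\cO\langle s\rangle$.

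The determinant of $G(Y+f(S),S)$ does not involve $S$. Applying Lemma \ref{lem:generic}(1) to the part of $G(y+f,s)$ of highest degree in $s$, we see that this degree is zero. Thus $G=(y-f)^q$. In particular $f\ne0$ and $\omega$ is an integer.

Now $H(y+f,s)$ satisfies the hypotheses again, and it either satisfies the conclusion with $\varphi=0$ or has a larger value of $\omega$. We repeat the process and let $\varphi$ be the sum of the polynomials $f$ obtained.
\end{proof}

\section{Reduction to an ample system}\label{sec:ample}

In this section and the next we fix $R$ and $w$ as in Theorem \ref{thm:main2}.

\begin{definition}
A \emph{system} consists of a map $\rho\colon R\to A[[\lambda]]\nc z$ that becomes a family at $\lambda=0$, together with series $g_1,\dots,g_N\in F[[\lambda]]\nc z$ such that:
\begin{enumerate}
\item the $g_j$ have no constant terms, and their linear parts in $(z,\lambda)$ are linearly independent;
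\item for some monic $\pi\in F[[\lambda]][T]$, the element $\pi(\rho(w))$ lies in the closed ideal generated by the $g_j$.
\end{enumerate}
Let $\ell_j$ and $Q_j$ be the linear and quadratic parts of $g_j|_{\lambda=0}$, regarded as linear and bilinear forms on $\bar F^M$. A \emph{relation} is a vector $c\in\bar F^N$ with $\sum c_j\ell_j=0$, and the \emph{defect} $d$ is the dimension of the space of relations. The system is \emph{ample} if $\bigcap\ker\ell_j$ has dimension at least two and, for each non-zero relation $c$, the form $Q_c=\sum c_jQ_j$ has rank at least $10d^2$ on $\bigcap\ker\ell_j$.
\end{definition}

The aim of this section is the following result.

\begin{proposition}\label{prop:ample}
There is an ample system.
\end{proposition}

We shall use two facts about ranks. Restricting a bilinear form to a subspace of codimension $h$ lowers its rank by at most $2h$. Also, if the $\ell_j$ and $Q_j$ are defined over a valuation ring, then the integral relations form a direct summand, which reduces injectively into the relations of the reduced forms. Consequently an upper bound for the defect, and a lower bound for the ranks of the $Q_c$ on the whole space, may be checked after specialization.

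Let $\rho$ be a family and let $K=\bar F$. Put $W=\rho(w)$, let $W_0$ be its constant term, and let $L=F(W_0)$. Let $C$ be the centralizer of $L$ in $A$, and let $m$ be the degree of $C$ over $L$. Since $L/F$ is separable, $A=C\oplus[W_0,A]$. Conjugating $\rho$ degree by degree, we may therefore assume that
$$W=W_0+H,\qquad H\in C\nc z.$$
Over $K$ this is a direct sum of $m\times m$ blocks $\alpha(W_0)+H_\alpha$, indexed by the $F$-embeddings $\alpha\colon L\to K$. A subscript $\alpha$ will always denote the image under $\alpha$.

We call $\rho$ \emph{regular} if the image of $H$ in $C[[z]]$ is $\mu^q$ for some $q$ and some $\mu\in L[[z]]$ with non-zero linear part. In that case let $y_\alpha$ be the linear part of $\mu_\alpha$, and write $\alpha\sim\beta$ if $y_\alpha$ and $y_\beta$ are proportional. By Galois symmetry the equivalence classes have a common size $\kappa$. We call $(m,q,\kappa)$ the \emph{type} of $\rho$.

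\begin{lemma}\label{lem:regular}
Let $\rho$ be a family and let $p\nmid r$. Then $W(Z)$ is diagonalizable, and its eigenvalues generate a separable extension $\Omega$ of $\Frac K[[Z]]$. If some eigenvalue is not in $K$, then the generic translation of size $r$ is regular. Its type $(m',q',\kappa')$ is described as follows. Each eigenvalue has multiplicity $m'$ and has the form $\nu^{q'}$, with $\nu\in\Omega$ and $d\nu\ne0$. Each $d\nu$ is proportional to exactly $\kappa'$ of these differentials.
\end{lemma}

\begin{proof}
The map $Z\mapsto\varpi P$ is injective on $K[[Z]]$. It sends $W(Z)$ to the constant term of the translate $W'$, which lies in a division algebra over a perfect field. Hence the minimal polynomial of $W(Z)$ is separable and its roots have a common multiplicity.

By Hensel's lemma, Taylor expansion at $\varpi P$ extends to $\Omega$. The commutative image of $W'$ is then diagonalizable, and its eigenvalues are the Taylor expansions, along $V$, of those of $W(Z)$. They have distinct constant terms and are conjugate over $F'$.

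An element of $\Omega$ has zero differential only if it lies in $\Omega^p$, and $\bigcap_n\Omega^{p^n}=K$. So an eigenvalue outside $K$ has the form $\nu^{q'}$ with $d\nu\ne0$. Since $\nu$ is invariant under conjugation, $d\nu$ vanishes on inner tuples and is determined by its restriction to $V$. The result follows.
\end{proof}

Let $\pi_0$ be the minimal polynomial of $W_0$. If $\pi_0(W)=0$, then $\rho$ with no equations is an ample system. If $\pi_0(W)\ne0$, then $\det\pi_0(W(Z))\ne0$ for some $r$ prime to $p$. A constant eigenvalue of $W(Z)$ would be a root of $\pi_0$, so Lemma \ref{lem:regular} gives a regular family.

We may therefore assume that regular families exist. We call a regular family \emph{extremal} if its type is lexicographically least among all regular families for $R$, and we fix an extremal family $\rho$.

\begin{lemma}\label{lem:extremal}
For every $r$ there is a monic $\chi_r\in L[[Z]][T]$ such that
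$$\det(T^q-H(Z))=\chi_r(T;Z)^{mq}.$$
If $p\nmid r$, then the generic translation of size $r$ is extremal. In this case the roots $\nu_{\alpha,1},\dots,\nu_{\alpha,r}$ of $\chi_{r,\alpha}$ can be numbered so that $\nu_{\alpha,i}$ restricts to $\mu_\alpha(z^{(i)})$ at $Z=\operatorname{diag}(z^{(1)},\dots,z^{(r)})$. The differentials $d\nu_{\alpha,i}$ and $d\nu_{\beta,j}$ are proportional if and only if $i=j$ and $\alpha\sim\beta$.
\end{lemma}

\begin{proof}
Let $p\nmid r$. At a generic diagonal tuple, $H_\alpha(Z)$ has the $r$ distinct non-constant eigenvalues $\mu_\alpha(z^{(i)})^q$, each of multiplicity $m$. So the generic translation is regular, of a type $(m',q',\kappa')$ with $m'\le m$. By minimality $m'=m$, and the minimal polynomial of $H_\alpha(Z)$ has degree $r$.

By Hensel's lemma its roots expand as power series in the off-diagonal entries, with constant terms $\mu_\alpha(z^{(i)})^q$. This embeds $\Omega$ in the fraction field of a power series ring over $\Frac K[[z^{(1)},\dots,z^{(r)}]]$. The roots are $q'$-th powers there, hence so are their constant terms. Thus $q'\le q$, and by minimality $q'=q$.

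Write the roots as $\nu_{\alpha,i}^q$. The coefficients of $\prod_i(T-\nu_{\alpha,i})$ are separable over $\Frac K[[Z]]$ and have their $q$-th powers in $K[[Z]]$, so they lie in $K[[Z]]$. This gives $\chi_r$, which is defined over $L$ because it is unique.

If $d\nu_{\alpha,i}$ and $d\nu_{\beta,j}$ are proportional, then restricting to diagonal tuples shows that $i=j$ and $\alpha\sim\beta$. Thus $\kappa'\le\kappa$. By minimality equality holds, which proves the converse.

Finally, for arbitrary $r$ we obtain $\chi_r$ by evaluating at $Z\oplus0$ in a larger size that is prime to $p$.
\end{proof}

Let $L_0\subseteq L$ be generated over $F$ by the ratios of the coefficients of the linear part of $\mu$. Then $\alpha\sim\beta$ if and only if $\alpha$ and $\beta$ agree on $L_0$. Make a linear change of variables over $L_0$, from $z$ to $(y,s)$, with $y$ proportional to the linear part of $\mu$. Let $\lambda$ be a single central variable and put $\theta(\lambda)=\mu|_{y=\lambda,\,s=0}$, so that $\theta'(0)\ne0$.

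\begin{lemma}\label{lem:equation}
There is $\varphi\in L_0[[\lambda]]\nc s$, vanishing at $s=0$, such that every monomial of $H(\lambda+y+\varphi,s)-\theta(\lambda)^q$ has degree at least $q$ in $y$. At $\lambda=0$ the series $\varphi$ has no linear part, and if $\varphi_2$ is its quadratic part, then
\begin{equation}\label{eq:jet}
H=(\theta'(0)y)^q+(\text{degree}>q),\qquad H|_{y=0}=(-\theta'(0)\varphi_2)^q+(\text{degree}>2q).
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:newton} over $L((\lambda))$, with $\cO=L[[\lambda]]$, to
$$\theta'(\lambda)^{-q}\big(H(\lambda+y,s)-\theta(\lambda)^q\big),\qquad D_r=(-\theta'(\lambda))^{-r}\chi_r(\theta(\lambda);\lambda+Y,S).$$
This gives $\varphi\in L[[\lambda]]\nc s$. If $\varphi_1$ is its linear part at $\lambda=0$, then $H$ has lowest part $(\theta'(0)(y-\varphi_1))^q$. Comparison with $\mu^q$ gives $\varphi_1=0$, and \eqref{eq:jet} follows. In particular $\chi_{r,\alpha}$ has lowest part $\det(T-y_\alpha(Z))$.

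It remains to prove that $\varphi_\alpha=\varphi_\beta$ when $\alpha\sim\beta$. Choose $r$ with $p\nmid r+1$. Invariance under block diagonal conjugation gives
$$\chi_{r+1,\alpha}\left(T;\begin{pmatrix}z&u\\v&Z\end{pmatrix}\right)=(T-\mu_\alpha(z))\chi_{r,\alpha}(T;Z)-B_\alpha+\cdots,$$
where $z$ is now a scalar tuple, $B_\alpha$ is bilinear in $u$ and $v$, and the omitted terms have degree at least four in $u,v$. The lowest part of $B_\alpha$ is $y_\alpha(u)\operatorname{adj}(T-y_\alpha(Z))y_\alpha(v)$, and
$$\nu_{\alpha,1}=\mu_\alpha(z)+\big(B_\alpha/\chi_{r,\alpha}\big)\big|_{T=\mu_\alpha(z)}+\cdots.$$

By Lemma \ref{lem:extremal}, the ratio of the derivatives of $\nu_{\alpha,1}$ with respect to the first entry of $y(u)$ and with respect to $y(z)$ is unchanged when $\alpha$ is replaced by $\beta$. Compare the coefficients of the first entry of $y(v)$, clear denominators, and specialize $z$ to $y=\lambda$, $s=0$. Writing $\Theta_\alpha=\chi_{r,\alpha}(\theta_\alpha(\lambda);Z)$, we obtain
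$$b_\alpha\,\theta_\beta'\,\Theta_\beta=b_\beta\,\theta_\alpha'\,\Theta_\alpha\quad\text{in }K[[\lambda,Z]],$$
where $b_\alpha$ has order $r-1$. The lowest part of $\Theta_\alpha$ is a scalar multiple of $\det(\lambda-Y)$, which is irreducible of degree $r$. So $\Theta_\alpha$ is prime and does not divide $b_\alpha$. Hence $\Theta_\alpha\mid\Theta_\beta$.

The substitution $y=\lambda+\varphi_\alpha$ kills $H_\alpha-\theta_\alpha^q$. So it kills $\Theta_\alpha$, and therefore also $\det(H_\beta(Z)-\theta_\beta^q)$. If $\varphi_\alpha\ne\varphi_\beta$, then after this substitution the lowest part in $s$ of $H_\beta-\theta_\beta^q$ is $(\theta_\beta'\psi)^qI$, where $\psi\neq0$ is the lowest part in $s$ of $\varphi_\alpha-\varphi_\beta$. By Lemma \ref{lem:generic}(1), $\det\psi(S)\ne0$ in all large sizes prime to $p$, and hence, by taking direct sums, in all large sizes. This is a contradiction.
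\end{proof}

Lemma \ref{lem:equation} attaches a system to every extremal family. Let $n=[L_0:F]$, write $\lambda=\sum\omega_j\lambda_j$ for an $F$-basis $\omega_1,\dots,\omega_n$ of $L_0$, and define $g_1,\dots,g_n$ over $F$ by
$$y-\lambda-\varphi=\sum\omega_jg_j.$$
Modulo the $g_j$ we have $W=W_0+\theta(\lambda)^q$, so we may take $\pi=N_{L/F}(T-W_0-\theta(\lambda)^q)$. Over $K$ the $g_j$ span the same space as the $n$ conjugates of $y-\lambda-\varphi$, one for each equivalence class. We shall show that the system attached to a large generic translation is ample, by comparing it with the following model.

\begin{lemma}\label{lem:model}
Let $y_1,\dots,y_n$ be pairwise non-proportional linear forms on $K^M$, none of them proportional to $z_1$. Let $P$ be a generic tuple of $r\times r$ matrices, with $r>n$. Let $\lambda_{\alpha i}$ and $e_{\alpha i}$ be the eigenvalues and spectral idempotents of $y_\alpha(P)$. For tuples of matrices $\delta,\delta'$ put
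$$\ell_{\alpha i}(\delta)=\tr(e_{\alpha i}y_\alpha(\delta)),\qquad
Q_{\alpha i}(\delta,\delta')=\sum_{j\ne i}\frac{\tr(e_{\alpha i}y_\alpha(\delta)e_{\alpha j}y_\alpha(\delta'))}{\lambda_{\alpha i}-\lambda_{\alpha j}}.$$
Then the relations among the $\ell_{\alpha i}$ form a space of dimension at most $n^2$. For each non-zero relation $c$, the form $Q_c$ has rank at least $(r-n)^2$ on $V_0$.
\end{lemma}

\begin{proof}
Choose $v\in K^M$ with $z_1(v)=0$ and all $y_\alpha(v)\ne0$. Specialize $P$ so that its diagonal entries are independent generic vectors $a_1,\dots,a_r$ and its off-diagonal entries all equal $\eta v$, with $\eta$ an indeterminate. We work over the ring of power series in $\eta$.

For an integral relation $c$, the matrices $C_\alpha=\sum_ic_{\alpha i}e_{\alpha i}$ satisfy $\sum_\alpha y_\alpha(v)C_\alpha=0$. Since $C_\alpha$ commutes with $y_\alpha(P)$, its $(i,j)$ entry for $i\ne j$ is
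$$\eta\,y_\alpha(v)\,\frac{c_{\alpha i}-c_{\alpha j}}{y_\alpha(a_i-a_j)}+O(\eta^2).$$
Hence the reduction of $c$ modulo $\eta$, which we again call $c$, satisfies
\begin{equation}\label{eq:skew}
h_{ij}=-h_{ji},\qquad\text{where}\quad h_{ij}=\sum_\alpha\frac{c_{\alpha i}\,y_\alpha(v)^2}{y_\alpha(a_i-a_j)}.
\end{equation}
It suffices to prove the two bounds at $\eta=0$ for the solutions of \eqref{eq:skew}.

Put $c_i=(c_{\alpha i})_\alpha$. The rational functions $1/y_\alpha$ are linearly independent. So if $c_i\ne0$, then $h_{ij}=0$ for at most $n-1$ indices $j\neq i$. It follows from \eqref{eq:skew} that a non-zero solution has $c_j=0$ for at most $n-1$ indices $j$. Thus $c$ is determined by $c_1,\dots,c_n$, which gives the first bound. Moreover at least $(r-n)^2$ of the $h_{ij}$ are non-zero. In terms of off-diagonal matrix units, $Q_c(vE_{ij},vE_{kl})$ equals $h_{ij}$ if $(k,l)=(j,i)$ and is zero otherwise. This gives the second bound.
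\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ample}]
Let $y_1,\dots,y_n$ represent the proportionality classes of the $y_\alpha$. After a linear change of variables over $F$, none is proportional to $z_1$. Take the generic translation of a large size $r$. It is extremal by Lemma \ref{lem:extremal}, and its system has one equation for each of the $nr$ pairs $(\alpha,i)$, with $\alpha$ running over the chosen representatives. We compute over the valuation ring of an algebraically closed valued extension of $\bar E((\varpi))$.

By \eqref{eq:jet}, the matrix $\varpi^{-q}H_\alpha(\varpi(P+\zeta))$ is integral, with reduction $I_m\otimes y_\alpha(P+\zeta)^q$. The eigenvalues of $y_\alpha(P)$ are distinct. So $y_\alpha(P+\zeta)$ is conjugate to a diagonal matrix, and the usual second order perturbation formula gives its entries as
$$\lambda_{\alpha i}+h_{\alpha i},\qquad h_{\alpha i}=\ell_{\alpha i}(\zeta)+Q_{\alpha i}(\zeta,\zeta)+\cdots.$$
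Likewise $\varpi^{-q}H_\alpha(\varpi(P+\zeta))$ is integrally conjugate to a direct sum of $r$ blocks of size $m$. After its constant term is subtracted, the $i$-th block reduces to a conjugate of $I_m\otimes h_{\alpha i}^q$.

Now apply \eqref{eq:jet} to the translated family. We may scale the equation indexed by $(\alpha,i)$, with linear and quadratic parts $\ell$ and $Q$, so that this block begins with $\ell^q$ and its restriction to $\ker\ell$ begins with $Q^q$. These descriptions are unaffected by conjugation. A homogeneous polynomial is determined by its $q$-th power, and is integral if that power is. So $\ell$ and $Q|_{\ker\ell}$ are integral, and they reduce to the restrictions of $\ell_{\alpha i}$ and $Q_{\alpha i}$. Extend $Q|_{\ker\ell}$ to an integral form on $V$ reducing to $Q_{\alpha i}$; the choice of extension does not affect ampleness.

The $\ell_{\alpha i}$ vanish on inner tuples, so restricting them to $V$ creates no new relations. By Lemma \ref{lem:model} and specialization, the defect is at most $n^2$. For each non-zero relation $c$, the rank of $Q_c$ on the common kernel of the $nr$ linear parts is at least
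$$(r-n)^2-2r-2nr.$$
This kernel has dimension at least $r^2-nr$. Since $n$ does not depend on $r$, the system is ample for large $r$.
\end{proof}

\section{Solving an ample system}\label{sec:solve}

Let $d$ be the least defect of an ample system. An ample system of defect $d$ can be simplified as follows. Recombine the equations so that the first $d$ have no linear terms in $z$. Keep $d$ of the parameters $\lambda_j$ on which the linear parts of these $d$ equations are independent, and set the others equal to zero. Then solve the remaining $N-d$ equations for $N-d$ of the variables $z_i$, by the formal implicit function theorem. After a last recombination we have a \emph{reduced} system
$$g(z;\lambda)=Q(z,z)-\lambda+(\text{terms in }\lambda^2,\ \lambda z,\ z^3),$$
where $g$, $Q$ and $\lambda$ have $d$ components, and $Q_c$ has rank at least $10d^2$ for every $c\ne0$.

If $d=0$, a reduced system is a family as required in Theorem \ref{thm:main2}. We assume that $d\geq1$ and prove the following.

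\begin{proposition}\label{prop:solve}
Some reduced system has a solution $z(s)\in F\nc{s_1,s_2,s_3}^M$ of $g(z(s);0)=0$ whose lowest part is $a_1s_1+a_2s_2+a_3s_3$, with $a_1,a_2,a_3\in F^M$ linearly independent.
\end{proposition}

For a tuple $t$ of commuting variables, the equation $g(t;\lambda)=0$ has a unique solution $\lambda=\Lambda(t)=Q(t,t)+\cdots$. We first introduce a measure of its inseparability.

Let $\lambda$ be a $d$-tuple of commutative power series without constant terms. A \emph{flag of type} $(q_1,\dots,q_e)$ for $\lambda$, where the $q_i$ are powers of $p$, is a part $y_1,\dots,y_e$ of a coordinate system with the following property, after the components of $\lambda$ are renumbered: modulo $(y_1,\dots,y_{i-1})$, every component of $\lambda$ is a $q_i$-th power and $\lambda_i\equiv y_i^{q_i}$. The empty flag is allowed.

Set $y_1,y_2,\dots$ equal to zero in turn. At the $i$-th step each component of $\lambda$ changes by a $q_i$-th power that is divisible by $y_i$. Therefore
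\begin{equation}\label{eq:flag}
\lambda_i\in y_i^{q_i}+(y_1^{q_1},\dots,y_{i-1}^{q_{i-1}}),\qquad
\lambda_j\in(y_1,\dots,y_e)\ \Longrightarrow\ \lambda_j\in(y_1^{q_1},\dots,y_e^{q_e}).
\end{equation}
In particular $(y_1,\dots,y_i)$ is the radical of $(\lambda_1,\dots,\lambda_i)$. The existence of a flag of a given type is unaffected by adjoining or discarding variables on which $\lambda$ does not depend.

We extend types by $q_i=\infty$ for $i>e$, and we agree that $0$ is the only $\infty$-th power. Among all reduced ample systems of defect $d$, and all flags for their tuples $\Lambda$, we fix a system and a flag $y_1,\dots,y_e$ whose type $(q_1,\dots,q_d)$ is lexicographically least.

Minimality will be used through the following observation. Suppose that $\lambda$ is defined over a perfect field and has a flag of type $(q_1,\dots,q_{i-1})$, generating an ideal $I$, and that its components are not all $q_i$-th powers modulo $I$. Let $q<q_i$ be greatest such that they are all $q$-th powers modulo $I$. Then one of the $q$-th roots has non-zero differential. Set the coordinates in the flag equal to zero, and set the other coordinates equal to $\varpi$ times new indeterminates. We call this the \emph{generic point of $I$}. The Taylor expansion of $\lambda$ at this point, with its constant term removed, has a flag of the smaller type $(q_1,\dots,q_{i-1},q)$.

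\begin{lemma}\label{lem:scalar}
We have $d\Lambda=0$, and the components of $\Lambda$ lie in $(y_1,\dots,y_e)$.
\end{lemma}

\begin{proof}
Let $t_0\in\varpi E[[\varpi]]^M$, with $E/F$ purely transcendental. Apply \eqref{eq:translate} with $r=1$, $P=\xi=0$, $t=t_0$, $\eps=\varpi$ and $\lambda_0=\Lambda(t_0)$, and divide the equations by $\eps^2$. The result is a system with integral coefficients, whose equations reduce to $Q(u+\zeta,u+\zeta)-Q(u,u)-\lambda$ for some vector $u$. (Condition (2) in the definition of a system survives any translation, because submodules of finitely generated $E[[\varpi]]$-modules are closed.)

If its defect were less than $d$, it would be ample, since $10d^2-2d\geq10(d-1)^2$. So its defect is $d$. This means that it has no linear terms in $\zeta$, and it is therefore ample. Taking $t_0$ generic gives $d\Lambda=0$. Taking $t_0$ to be the generic point of $(y_1,\dots,y_e)$ gives the second assertion, by minimality of the type.
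\end{proof}

It follows that every $q_i$ is at least $p$, and that $g(t+z;\Lambda(t))$ has no terms of degree less than two in $z$. Looking at the quadratic part of $\Lambda$, we also see that $Q(u,v)=-Q(v,u)$, and that $Q(u,u)=0$ if the linear parts $\bar y_i$ of the $y_i$ all vanish on $u$.

Choose $v_1,\dots,v_e\in F^M$ dual to the $\bar y_i$. We claim that there are $a_1,a_2,a_3\in F^M$ with
\begin{equation}\label{eq:isotropic}
\bar y_i(a_k)=0,\qquad Q(a_k,v_i)=0,\qquad Q(a_k,a_l)=0
\end{equation}
for all $i,k,l$, such that the $3d$ linear forms $Q_j(a_k,\cdot)$ are independent. Suppose that the $a_l$ with $l<k$ have been chosen. Then \eqref{eq:isotropic} confines $a_k$ to a subspace $U_1$ of codimension at most $d^2+3d$. The earlier forms $Q_j(a_l,\cdot)$ cut out a subspace $U_2$ of codimension at most $2d$. Each $Q_c$ with $c\neq0$ has rank at least $d$ on $U_1\times U_2$. So the vectors $a\in U_1$ with $Q_c(a,U_2)=0$ for some $c\in\mathbb P^{d-1}$ lie in a proper subvariety, and we choose $a_k$ outside it.

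Choose vectors $b_{jk}$ dual to the forms $Q_j(a_k,\cdot)$. Let $U$ be a complement to $\sum Fa_k$ that contains all the $v_i$ and $b_{jk}$.

We now compare the commutative solutions with matrix solutions. Let $r\ge2$ be prime to $p$, and put $\tau=r^{-1}\tr$. Let $S=(S_1,S_2,S_3)$ be generic traceless matrices, let $B$ be the polynomial ring over $F$ in their coordinates, and write $aS=\sum a_kS_k$.

Let $B'$ be a local $B$-algebra over which $(X_k)\mapsto\sum[S_k,X_k]$ maps onto the traceless matrices. This holds when the reductions of the $S_k$ have scalar commutant. So it holds for $B'=\Frac B$. It also holds for $B'=B_{\mathfrak p}$ with $\mathfrak p$ of height one, since two of the $S_k$ remain generic modulo $\mathfrak p$. Introduce commuting variables $t$, $\eps$, $\lambda'$ and $\xi$, where $\xi$ ranges over $U\otimes\mathfrak{sl}_r$, and put
\begin{equation}\label{eq:chart}
z=t+\eps(aS+\xi),\qquad\lambda=\Lambda(t)+\eps^2\lambda'.
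\end{equation}
Then $g(z;\lambda)$ is divisible by $\eps^2$. Let $\cP$ be the quotient of $B'[[t,\eps,\xi,\lambda']]$ by the entries of $\eps^{-2}g(z;\lambda)$. These equations have no constant terms, and their linear parts in $\xi$ and $\lambda'$ are
\begin{equation}\label{eq:linear}
\sum_k[S_k,Q_j(a_k,\xi)]-\lambda_j',\qquad 1\le j\le d.
\end{equation}
The map \eqref{eq:linear} is onto $M_r^d$. Hence $\cP$ is a power series ring over $B'$, with $t$ and $\eps$ among its coordinates.

\begin{lemma}\label{lem:chart}
Let $B'=\Frac B$. The tuple $\lambda\in\cP^d$ has a flag $\tilde y_1,\dots,\tilde y_e$ of type $(q_1,\dots,q_e)$, and its components lie in $(\tilde y_1,\dots,\tilde y_e)$. Moreover
$$\tilde y_i=y_i(t)+\eps\Phi_i,$$
where $\Phi_i$ vanishes at the origin, and so do its derivatives along the tangent vectors $\xi=v_h\otimes X$ with $X$ traceless.
\end{lemma}

\begin{proof}
We first work with a twisted form of $\cP$. Let $S^0$ be a generic traceless triple in $\Delta_r$. Extend the centre to a perfect field $E$ by adjoining the coordinates of $S^0$ and taking the perfect closure, and call the resulting algebra $\Delta$. Replace $M_r$ by $\Delta$, and $S$ by $S^0+\sigma$, where $\sigma$ is a traceless triple of formal variables. We obtain a power series ring $\cP^\Delta$ over $E$.

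Suppose that $\tilde y_1,\dots,\tilde y_{i-1}\in\cP^\Delta$ have been found, with $\tilde y_h\equiv y_h(t)$ modulo $\eps$, and let $I$ be the ideal they generate. Here $i\le e+1$. We claim that the components of $\lambda$ are $q_i$-th powers modulo $I$.

Take the generic point of $I$, with $\eps$ among the remaining coordinates. Translate the system to this point by \eqref{eq:translate}, with $P=aS^0$. As new equations take the $dr^2$ coordinates of $\eps^{-2}g$ in a basis of $\Delta$. They are integral and reduce to $Q(P+\zeta,P+\zeta)-\lambda$. By \eqref{eq:linear} their linear parts are independent, and the relations of the reduction are the functionals $c\otimes\tr$. For $c\ne0$ the corresponding form is the tensor product of $Q_c$ with the trace form, which has rank at least $10d^2r^2$ on $\Delta^M$. So the new system has defect at most $d$, and the ranks in the definition of ampleness are at least $(10d^2-2-2d)r^2\ge10d^2$. It is therefore ample, and its defect equals $d$.

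Since $\eps\ne0$ at our point, \eqref{eq:chart} identifies the formal neighbourhood of the point with the product of the $\eps$-line and the germ of the solutions of $g=0$ in $\Delta$. The latter is the product of a conjugation orbit and the germ of the commutative solutions of the new system, because $V$ is transverse to the inner tuples. The function $\lambda$ depends only on this last factor. So if the claim failed, the reduced form of the new system would have a flag of smaller type. This proves the claim.

For $i=e+1$ the claim says that the components of $\lambda$ lie in $I$. For $i\le e$, the $q_i$-th root of $\lambda_i$ modulo $I$ is congruent to $y_i(t)$ modulo $I+(\eps)$, so it lifts to an element $\tilde y_i\equiv y_i(t)$ modulo $\eps$. This completes the induction in $\cP^\Delta$.

After $\Delta$ is split, $\cP^\Delta$ is obtained from $\cP$ by Taylor expansion of the coefficients at $S^0$. An element of $\Frac B$ is a $q$-th power if its Taylor expansion is, and the root of an element of $B_{\mathfrak p}$ lies in $B_{\mathfrak p}$. Hence the same induction produces the $\tilde y_i$ over $\Frac B$, and also over each $B_{\mathfrak p}$ with $\mathfrak p$ of height one.

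Two choices of $\tilde y_i$ differ by an element of $I\cap(\eps)=\eps I$, and $I\subseteq(t,\eps)$. So $\Phi_i$ is well defined modulo $(t,\eps)$. Its value at the origin and its derivative along $v_h\otimes X$, for $X\in\mathfrak{sl}_r(F)$, therefore lie in every $B_{\mathfrak p}$, and hence in $B$. For $c\in F^*$, the substitution $(S,\xi,\eps,\lambda')\mapsto(cS,c\xi,c^{-1}\eps,c^2\lambda')$ preserves \eqref{eq:chart}. It follows that the value is linear in $S$, while the derivative is independent of $S$ and linear in $X$. Both are invariant under conjugation by $\mathrm{GL}_r(F)$. There is no non-zero invariant linear form on traceless matrices, so both vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:solve}]
Write $s=(s_1,s_2,s_3)$. In each degree of $F\langle s\rangle$, the sums of commutators are spanned by the elements $[s_k,u]$. Fix a graded complement to them.

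Given series $\eta_1,\dots,\eta_e\in F\nc s$ of order at least two, define
$$z(\eta)=\sum a_ks_k+\sum v_i\eta_i+\sum b_{jk}u_{jk},$$
where the $u_{jk}$ have order at least two and are determined as follows. By \eqref{eq:isotropic}, $g(z(\eta);0)$ has order at least three. The terms of $z(\eta)$ of degree $n-1\geq2$ contribute exactly $\sum_k[s_k,u_{jk}^{(n-1)}]$ to the part of $g_j$ of degree $n$, where the superscript denotes a homogeneous component. So we can choose the $u_{jk}$ degree by degree, by a fixed rule, so that all the homogeneous parts of $g(z(\eta);0)$ lie in the complement. The terms of the $u_{jk}$ of degree at most $h$ then depend only on the terms of $\eta$ of degree less than $h$.

Let $n=n(\eta)$ be the order of $g(z(\eta);0)$. If $n=\infty$ we are done. Otherwise let $\Psi=(\Psi_1,\dots,\Psi_d)$ be its part of degree $n$.

Let $X$ be a triple of generic $r\times r$ matrices, with traceless part $S$, and evaluate $z(\eta)$ at $s=\eps X$. Together with $\lambda=0$, this has the form \eqref{eq:chart}, with $t$, $\xi$ and $\lambda'$ all $O(\eps)$. It satisfies the equations of $\cP$ modulo $\eps^{n-2}$. By Hensel's lemma we can change $\xi$ and $\lambda'$ by $O(\eps^{n-2})$ to obtain a homomorphism $\gamma_\eta\colon\cP\to F(X)[[\eps]]$. Taking traces in \eqref{eq:linear} gives
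$$\gamma_\eta(\lambda)=\eps^n\tau(\Psi(X))+O(\eps^{n+1}).$$
By \eqref{eq:isotropic} and Lemma \ref{lem:chart}, each $\gamma_\eta(\tilde y_i)$ is $O(\eps^2)$.

Let $i$ be least with $\Psi_i\ne0$, and suppose that $r\ge n$. By Lemma \ref{lem:generic}(2), $i$ is also least with $\tau(\Psi_i(X))\ne0$. Apply \eqref{eq:flag} to the flag $\tilde y_1,\dots,\tilde y_e$. We find that $i\le e$, that $\gamma_\eta(\tilde y_i)$ has order $h=n/q_i\ge2$, and that its leading coefficient is a $q_i$-th root of $\tau(\Psi_i(X))$ in $F(X)$. By Lemma \ref{lem:generic}(2) again, $\Psi_i\equiv f^{q_i}$ modulo commutators, with $f$ homogeneous of degree $h$. The data $i$, $h$ and $f$ can be chosen independently of $r$, and for all admissible $r\ge n$ we have
\begin{equation}\label{eq:leading}
\gamma_\eta(\tilde y_i)=\eps^h\tau(f(X))+O(\eps^{h+1}),\qquad\tau(f(X))\ne0.
\end{equation}

Let $\eta'$ be obtained by replacing $\eta_i$ with $\eta_i-f$. We call this a \emph{step of type $(i,h)$}. We have $z(\eta')=z(\eta)-v_if$ up to degree $h$, and $g$ is unchanged up to degree $h+1$. Since $n\ge2h\ge h+2$, we also have $n(\eta')\ge h+2$. So the corrections made in forming $\gamma_\eta$ and $\gamma_{\eta'}$ are $O(\eps^h)$.

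In passing from $\gamma_\eta$ to $\gamma_{\eta'}$, therefore, $t$ changes by $-\eps^h\tau(f(X))v_i+O(\eps^{h+1})$, and $\xi$ changes by $\eps^{h-1}v_i\otimes X'+O(\eps^h)$ with $X'$ traceless. By Lemma \ref{lem:chart} each $\Phi_l$ changes by $O(\eps^h)$. Thus
\begin{equation}\label{eq:step}
\gamma_{\eta'}(\tilde y_l)=\gamma_\eta(\tilde y_l)-\delta_{il}\,\eps^h\tau(f(X))+O(\eps^{h+1}),\qquad 1\le l\le e.
\end{equation}

Start with $\eta=0$ and perform steps for as long as possible. If the process stops, we have a solution. Suppose that it does not. We claim that each degree $h$ occurs in only finitely many steps. Otherwise take the least $h$ that occurs infinitely often. From some point on all steps have degree at least $h$. After that point, take two successive occurrences of one type $(i,h)$, and take $r$ larger than all the orders $n$ that occur from the first to the second. By \eqref{eq:leading} and \eqref{eq:step}, the first step makes the coefficient of $\eps^h$ in $\gamma_\eta(\tilde y_i)$ zero, and the intervening steps leave it zero. This contradicts \eqref{eq:leading} at the second step.

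So the degrees $h$ tend to infinity. Hence $\eta$ and $z(\eta)$ converge, and the orders $n\ge2h$ tend to infinity. The limit of $z(\eta)$ is the required solution.
\end{proof}

\section{Proof of Theorems \ref{thm:main2} and \ref{thm:main1}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
By Proposition \ref{prop:ample} there is an ample system. If the least defect is zero, we have already seen that the theorem holds. Otherwise take the system and the solution given by Proposition \ref{prop:solve}. The substitution $\lambda\mapsto0$, $z\mapsto z(s)$ is a continuous homomorphism $A[[\lambda]]\nc z\to A\nc{s_1,s_2,s_3}$. It kills the $g_j$, and so it kills $\pi(\rho(w))$. Since $a_1,a_2,a_3$ are linearly independent, its composite with $\rho$ is a family.
\end{proof}

The deduction of the main theorem follows the scheme of \cite{OAI}.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
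We construct countable fields $k=k_0\subseteq k_1\subseteq\cdots$ and ring homomorphisms $R_0\to R_1\to\cdots$. Each $R_i$ will be a $k_i$-algebra with a family $R_i\to A_i\nc z$, and it will be generated by the images of $x$ and $y$ together with the inverses of finitely many polynomials in them. We start with $R_0=k\langle x,y\rangle\subseteq\bar k\nc{x,y}$.

At stage $i$ we choose an element $w_i\in k_i\langle x,y\rangle$. By a diagonal enumeration we arrange that every element of every $k_j\langle x,y\rangle$ is chosen at some stage. Theorem \ref{thm:main2} gives a family $\rho\colon R_i\to A_{i+1}\nc z$ and a monic polynomial $\pi_i$ over the centre of $A_{i+1}$ with $\pi_i(\rho(w_i))=0$. After a generic translation we may assume that $A_{i+1}$ has degree greater than $i$.

The constant terms of the words in $x$ and $y$ span $A_{i+1}$ over its centre, because their span is a finite-dimensional subalgebra and so is closed under inverses. A central simple algebra of degree greater than $i$ satisfies no polynomial identity of degree $i+1$. So the standard polynomial of degree $i+1$, evaluated at suitable words in $x$ and $y$, gives an element $u_i$ whose image has non-zero constant term. Let $k_{i+1}$ be generated over $k_i$ by the coefficients of $\pi_i$. Let $R_{i+1}$ be the $k_{i+1}$-subalgebra of $A_{i+1}\nc z$ generated by $\rho(R_i)$ and $\rho(u_i)^{-1}$. Its inclusion is a family.

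Put $k_\infty=\bigcup k_i$. Taking constant terms gives a $k_\infty$-algebra homomorphism from $\varinjlim R_i$ to a non-principal ultraproduct of the $A_i$, which is a division ring. Let $D$ be the image of $k_\infty\langle x,y\rangle$. It is a countable domain that is algebraic over $k_\infty$, so it is a division ring. It is algebraic over its centre $F\supseteq k_\infty$, and it is generated over $F$ by $x$ and $y$.

Each $u_i$ is invertible in $\varinjlim R_i$, so its image in $D$ is non-zero. Hence $D$ satisfies no standard identity, and it is infinite-dimensional over $F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ML}]
A generator of a free $F$-algebra is transcendental over $F$. So the result follows from Theorem \ref{thm:main1} in positive characteristic, and from the example of \cite{OAI} in characteristic zero.
\end{proof}

\end{document}
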